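# Invariant fibrations of endomorphisms of $\mathbb P^k$ are monomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the distributions, foliations and rational fibrations preserved by an endomorphism of $\mathbb P^k$, in every dimension and codimension. In suitable linear coordinates, every invariant fibration is a monomial map followed by a generically finite map. We then prove the sharp form of the theorem of Dupont and Taflin on fibered endomorphisms. The decomposition of the equilibrium measure holds with no hypothesis on the base or on the indeterminacy set. We find exactly which Green currents satisfy their factorization. We also show that their hypothesis can fail, and give a normal form for the fibrations that satisfy it.

## 1. Introduction

Throughout, $f$ is a holomorphic endomorphism of $\mathbb P^k$, $k\ge2$, of algebraic degree $d\ge2$, and $F$ is a homogeneous lift of $f$ to $\mathbb C^{k+1}$. We write $T$ for its Green current, $J_t=\operatorname{supp}T^t$, and $\mu=T^k$. The sum of the Lyapunov exponents of the equilibrium measure of a map $g$ is denoted by $\Lambda_g$.

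An *invariant fibration* is a dominant rational map $\pi:\mathbb P^k\dashrightarrow Y$ to an irreducible projective variety of dimension $r$, $0<r<k$, such that $\pi\circ f=\theta\circ\pi$ for some rational self-map $\theta$ of $Y$. We put $q=k-r$ and write $I$ for the indeterminacy set of $\pi$.

### Known results

Extending Jonsson's work on skew products [J], Dupont and Taflin proved the following.

**Theorem** ([DT, Theorem 1.1]). *Suppose that $Y=\mathbb P^r$, that $\theta$ is holomorphic, and that*
$$I\cap J_q=\varnothing. \tag{H}$$
*Let $S$ be $\pi^*T_\theta$ normalized to have mass one. Then $S^j\ne T^j$ and $T^{q+j}=T^q\wedge S^j$ for $1\le j\le r$. In particular $\mu=T^q\wedge S^r$ and $\pi_*\mu=\mu_\theta$.*

They note that (H) holds for $k=2$ and for linear projections, and that they know no example where it fails. For linear projections they also prove a Bedford–Jonsson formula, which gives $\Lambda_f-\Lambda_\theta\ge\frac{q+1}2\log d$.

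On $\mathbb P^2$, invariant pencils were classified by Dabija and Jonsson [DJ], and invariant foliations by Favre and Pereira [FP, Theorem C]. In higher dimension, Lo Bianco, Pereira, Rousseau and Touzet [LPRT] obtain structure results for invariant codimension one foliations and Pfaff equations. Zhang [Z] determines the rational quotients of a *general* endomorphism. To my knowledge, invariant fibrations and foliations of arbitrary codimension had not been classified for any $k\ge3$. The related linearity conjecture for totally invariant subvarieties was recently settled [LM]; we do not use it.

### New results

A *distribution* is a saturated subsheaf $E$ of the tangent sheaf $\mathcal T$ of $\mathbb P^k$. It is *invariant* if $Df_x(E_x)=E_{f(x)}$ for general $x$. Integrability is not assumed.

**Theorem A.** *Let $E$ be an invariant distribution of rank $q$, $0<q<k$. Then $E\simeq\mathcal O(1)^{\oplus a}\oplus\mathcal O^{\oplus b}$ with $a+b=q$. Put $s=k-a$. There are linear coordinates $(y,z)\in\mathbb C^{s+1}\times\mathbb C^a$, a $(b+1)$-dimensional space $\mathfrak g$ of diagonal matrices of size $s+1$ containing the identity, and a permutation matrix $\sigma$ normalizing $\mathfrak g$, such that:*

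1. *At a general point, $E$ is spanned by the images of the vector fields $\partial/\partial z_i$ and $(Xy,0)$, $X\in\mathfrak g$. In particular $E$ is integrable.*
2. *$F(y,z)=(H(y),R(y,z))$, where $H^{-1}(0)=\{0\}$ and*
$$H(e^Xy)=e^{d\,\sigma X\sigma^{-1}}H(y)\qquad(X\in\mathfrak g).$$

*Conversely, an endomorphism as in (2) preserves the distribution described in (1).*

The identity in (2) says that every monomial $y^\alpha$ in the $i$-th coordinate of $\sigma^{-1}H$ satisfies $\sum_j\alpha_jX_{jj}=dX_{ii}$ for all $X\in\mathfrak g$. Every distribution as in (1) occurs, since the power map preserves it.

For an invariant fibration, $a,b,y,z,H,R$ refer to the distribution $E=\ker D\pi$. For general $w\in Y$ put
$$L_w=\overline{\pi^{-1}(w)},\qquad \mu_w=\frac{T^q\wedge[L_w]}{\deg L_w}.$$

**Theorem B.** *Let $\pi$ be any invariant fibration.*

1. *We have $\pi=\psi(y^{\gamma_1},\dots,y^{\gamma_r})$, where the $y^{\gamma_i}$ are Laurent monomials of degree $0$ and $\psi$ is a generically finite rational map.*
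2. *The map $\theta$ has topological degree $d^r$. For very general $w$, the measures $d^{-rn}\sum_{\theta^n(w')=w}\delta_{w'}$ converge to a measure $\mu_\theta$ independent of $w$, the equilibrium measure of $\theta$. Moreover*
$$\pi_*\mu=\mu_\theta,\qquad \mu=\int_Y\mu_w\,d\mu_\theta(w).$$
3. *Suppose $Y$ is smooth. The Lyapunov exponents of $\mu$ consist of those of $\mu_\theta$, of $b$ exponents equal to $\log d$, and of $a$ further exponents. The difference $\Lambda_f-\Lambda_\theta$ equals $q\log d$ if $a=0$, and is given by the Bedford–Jonsson type formula (3.2) otherwise. In all cases $\Lambda_f-\Lambda_\theta\ge\frac{q+1}2\log d$.*

To have a Green current on the base, call the fibration *polarized* if $Y\subset\mathbb P^N$ and $\theta$ is given by a homogeneous polynomial map $\Theta$ whose components have no common zero on $Y$. This covers $Y=\mathbb P^r$ with $\theta$ holomorphic. After a suitable embedding, it also covers every polarized endomorphism of a possibly singular variety.

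Write $\pi=[P]$, where the components of $P$ have degree $\kappa$ and no common factor, and put $S=\kappa^{-1}\pi^*T_\theta$. Products involving $S$ are taken on $\mathbb P^k\setminus I$, where $S$ has continuous potentials, and extended by zero. Let $\deg_j\pi$ be the degree of the closure of the preimage in $\mathbb P^k\setminus I$ of a general linear subspace of codimension $j$. Put $e_j=\kappa^{-j}\deg_j\pi$.

**Theorem C.** *Let $\pi$ be any polarized invariant fibration.*

1. *For $0\le j\le r$ we have $T^{k-j}\wedge S^j=e_j\mu$, with $0<e_j\le1$. In particular $\mu=e_r^{-1}\,T^q\wedge S^r$.*
2. *Let $t\ge0$ and $j\ge1$ satisfy $t+j\le k$. Then*
$$T^{t+j}=T^t\wedge S^j\iff\dim I<t\iff I\cap J_t=\varnothing.$$
3. *We have $q-1\le\dim I\le k-2$, and every value in this range occurs with $Y=\mathbb P^r$. Thus (H) always holds when $r=1$, and it can fail whenever $2\le r<k$.*
4. *(H) holds if and only if, in suitable linear coordinates,*
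$$P=Q(m_0,\dots,m_r),$$
*where $m_0,\dots,m_r$ are nonconstant monomials in pairwise disjoint sets of variables, and $Q$ is a polynomial map, homogeneous for the weights $\deg m_i$, with $Q^{-1}(0)=\{0\}$.*

The theorem of [DT] follows from B(2) and the cases $t=0$ and $t=q$ of C(2).

The proof of Theorem A starts from the trace splitting that Kawakami and Totaro [KT], following Fujino, used to prove Bott vanishing. Chang and Luo [CL] applied such a splitting to ideal sheaves. We apply it to $E\otimes\Omega^k\subset\Omega^{k-1}$. The resulting range of vanishing is exactly what is needed to split $E$.

## 2. Proof of Theorem A

### Step 1. Vanishing

We claim that
$$H^i(\mathbb P^k,E(j))=0\qquad\text{for } i>0,\ j\ge-k. \tag{2.1}$$

Contraction identifies $\mathcal T\otimes\Omega^k$ with $\Omega^{k-1}$. Let $\mathcal K\subset\Omega^{k-1}$ be the image of $E\otimes\Omega^k$. It is saturated, and $\mathcal K\simeq E(-k-1)$.

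Since $f$ is finite, there are $\mathcal O$-linear maps
$$\Omega^{k-1}\xrightarrow{\ f^*\ }f_*\Omega^{k-1}\xrightarrow{\ \mathrm{Tr}\ }\Omega^{k-1}$$
whose composition is multiplication by $d^k$ (see [KT, §2.2]). Away from the critical values, $\mathrm{Tr}$ is the sum of the pull-backs by the local inverse branches of $f$. It extends across the critical values because the direct image of a holomorphic form is a $\bar\partial$-closed current of type $(k-1,0)$, hence a holomorphic form.

For a local biholomorphism $g$, a vector field $v$ and a $k$-form $\omega$, we have $g^*(\iota_v\omega)=\iota_{g^*v}\,g^*\omega$. At general points, $f$ and its inverse branches preserve $E$. So $f^*$ and $\mathrm{Tr}$ send sections of $\mathcal K$ to forms that lie in $\mathcal K$ generically, and therefore everywhere, by saturation.

Thus $\mathcal K$ is a direct summand of $f_*\mathcal K$. The projection formula and the finiteness of $f$ give injections
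$$H^i(\mathcal K(j))\hookrightarrow H^i(\mathcal K(dj))\hookrightarrow H^i(\mathcal K(d^2j))\hookrightarrow\cdots.$$
For $i>0$ and $j\ge1$ these groups are eventually zero, by Serre vanishing. This proves (2.1).

### Step 2. Splitting

Let $V=\mathbb C^{k+1}$. Let $\widehat E\subset V\otimes\mathcal O(1)$ be the preimage of $E$ in the Euler sequence
$$0\to\mathcal O\to V\otimes\mathcal O(1)\to\mathcal T\to0.$$
It is saturated of rank $q+1$. It satisfies (2.1), because $E$ and $\mathcal O$ do. Put
$$U=H^0(\widehat E(-1))\subset V,\qquad a=\dim U,\qquad W=V/U,$$
and let $p:V\to W$ be the projection. We have $W\ne0$, since $a\le q+1\le k$. The sheaf
$$\mathcal Q=\widehat E/(U\otimes\mathcal O(1))$$
is a saturated subsheaf of $W\otimes\mathcal O(1)$.

Let $1\le j\le k$. Neither $U\otimes\mathcal O(1-j)$ nor $\widehat E(-j)$ has higher cohomology. They have the same global sections, namely $U$ for $j=1$ and $0$ for $j\ge2$. Hence
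$$H^i(\mathcal Q(-j))=0\qquad\text{for all } i\ge0,\ 1\le j\le k.$$

This forces $\mathcal Q$ to be trivial, by the standard argument for Ulrich sheaves [ES], which we recall. The sheaf $\mathcal Q$ is $0$-regular in the sense of Castelnuovo and Mumford, so it is globally generated and has no higher cohomology. Its Hilbert polynomial vanishes at $-1,\dots,-k$, so it equals $\operatorname{rk}(\mathcal Q)\binom{t+k}{k}$. Therefore
$$\mathfrak g:=H^0(\mathcal Q)\subset\operatorname{Hom}(V,W)$$
has dimension $\operatorname{rk}\mathcal Q$. The surjection $\mathfrak g\otimes\mathcal O\to\mathcal Q$ has a torsion-free kernel of rank zero, so it is an isomorphism.

The Euler field maps to the nonzero element $p\in\mathfrak g$. Write $\dim\mathfrak g=b+1$, so that $a+b=q$. Then $E$ is an extension of $(\mathfrak g/\mathbb Cp)\otimes\mathcal O$ by $U\otimes\mathcal O(1)$. It splits because $H^1(\mathcal O(1))=0$. Thus $E\simeq\mathcal O(1)^{\oplus a}\oplus\mathcal O^{\oplus b}$.

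### Step 3. Descent to $W$

Let $X_0,\dots,X_b$ be a basis of $\mathfrak g$. The quotient of $W\otimes\mathcal O(1)$ by $\mathcal Q$ is torsion-free, hence locally free in codimension one. So the vectors $X_j(x)\in W$ are linearly independent for $x$ outside a cone $\Sigma\subset V$ of codimension at least $2$.

For general $x$ we have $\widehat E_x=p^{-1}(\operatorname{span}_jX_j(x))$, and invariance gives $DF(x)\widehat E_x=\widehat E_{F(x)}$. Let $\xi:V\to V$ be either a constant map with value in $U$, or a linear map with $p\xi\in\mathfrak g$. Then
$$p\,DF(x)\,\xi(x)=\sum_{j=0}^b\varphi_j(x)\,X_j(F(x))$$
for unique rational functions $\varphi_j$. By Cramer's rule they are regular outside $F^{-1}(\Sigma)$, which has codimension at least $2$ because $F$ is finite. So they are polynomials. By uniqueness they are homogeneous, of degree $-1$ if $\xi$ is constant and of degree $0$ if $\xi$ is linear.

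For constant $\xi$ this forces $\varphi_j=0$. Hence $pF$ is invariant under translation by $U$, and $pF=Hp$ for a homogeneous map $H:W\to W$ of degree $d$. The set $p^{-1}(H^{-1}(0))=F^{-1}(U)$ has dimension $a$, so $H^{-1}(0)=\{0\}$. Thus $H$ is finite and surjective, and $F(U)=U$.

For linear $\xi$ the $\varphi_j$ are constants. We obtain a linear map $A:\mathfrak g\to\mathfrak g$ such that
$$DH(px)\,X(x)=(AX)(F(x))\qquad(X\in\mathfrak g,\ x\in V).$$
Since $DH$ is generically invertible, $A$ is injective, hence bijective.

Now take $x\in U$. As $d\ge2$, we have $DH(0)=0$, so $AX$ vanishes on $F(U)=U$. Since $A$ is onto, every element of $\mathfrak g$ vanishes on $U$. We may therefore regard $\mathfrak g$ as a subspace of $\operatorname{End}(W)$ containing the identity, and
$$DH(y)\,Xy=(AX)H(y). \tag{2.2}$$
So $H$ sends integral curves of $X$ to integral curves of $AX$:
$$H(e^Xy)=e^{AX}H(y). \tag{2.3}$$

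### Step 4. The space $\mathfrak g$ is diagonalizable

Choose $n\geq 1$ with $d^n\ge\dim W$, and consider the linear algebraic group
$$\Gamma=\{(g,g')\in GL(W)\times GL(W):\ H^n\circ g=g'\circ H^n\}.$$
There is $c>0$ with $c^{-1}\|y\|^{d^n}\le\|H^n(y)\|\le c\|y\|^{d^n}$ for all $y$. Consequently
$$\|g\|^{d^n}\le c^2\|g'\|\qquad\text{for }(g,g')\in\Gamma.$$

Suppose that $(g,g')\in\Gamma$ is unipotent. Then $\|g'^{\,l}\|=O(l^{\dim W-1})$ as $l\to\infty$. If $g\ne1$, then $\|g^l\|$ grows at least linearly, which contradicts the inequality. So $g=1$, and then $g'=1$ because $H^n$ is onto.

By the Jordan decomposition, all elements of $\Gamma$ are semisimple. A connected linear algebraic group with this property is a torus [B, §11.5]. By (2.3), the identity component of $\Gamma$ contains $(e^{tX},e^{tA^nX})$ for all $X\in\mathfrak g$ and $t\in\mathbb C$. Hence $\mathfrak g$ is simultaneously diagonalizable.

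### Step 5. The map $A$

Write $W=\bigoplus W_\chi$, where $\chi\in\mathfrak g^*$ runs over the weights. For $y\in W_\chi$, equation (2.2) and Euler's identity give
$$(AX)H(y)=d\,\chi(X)H(y).$$
Thus $H(W_\chi)\subset W_{\chi'}$, where $\chi'=d\,\chi\circ A^{-1}$. Since $H$ is finite, $\dim W_{\chi'}\ge\dim W_\chi$. The map $\chi\mapsto\chi'$ is injective, so it permutes the weights and preserves their multiplicities.

Choose a basis of weight vectors and a permutation matrix $\sigma$ with $\sigma W_\chi=W_{\chi'}$ for all $\chi$. Both $AX$ and $d\,\sigma X\sigma^{-1}$ act on $W_{\chi'}$ by the scalar $d\chi(X)$, so they are equal. Choosing a splitting $V=W\oplus U$ now gives (1) and (2).

Conversely, assume (2). Then $DF$ preserves the span of the $\partial/\partial z_i$. Modulo this span, it sends $(Xy,0)$ to $(d\,\sigma X\sigma^{-1}H(y),0)$. So the distribution in (1) is invariant. ∎

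## 3. Proof of Theorem B

We use the following standard facts, for which we refer to [DS].

- **(F1)** The wedge product of positive closed $(1,1)$-currents with continuous potentials and a positive closed current $Z$ is well defined, symmetric in the $(1,1)$-currents, and continuous in $Z$. If $Z$ is integration on a pure-dimensional variety, the product gives no mass to analytic sets containing no component of that variety. On a compact Kähler manifold its mass is computed in cohomology.
- **(F2)** We have $f^*T=dT$ and $f^{-1}(J_t)=J_t$. If $\omega$ is a smooth positive closed $(t,t)$-form of mass one, then $d^{-tn}(f^n)^*\omega\to T^t$.
- **(F3)** There is a proper algebraic set $\mathcal E$ such that $d^{-kn}(f^n)^*\nu\to\mu$ for every probability measure $\nu$ with $\nu(\mathcal E)=0$.
- **(F4)** The measure $\mu$ is invariant and ergodic. It integrates $\log|\varphi|$ for every nonzero rational function $\varphi$.

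### Proof of (1)

The distribution $E=\ker D\pi$ is invariant of rank $q$, so Theorem A applies. Note that $s=r+b$. Embed $Y$ in a projective space and write $\pi=[P]$, where the components of $P$ have no common factor.

Let $\xi$ be one of the vector fields in Theorem A(1). Since $\pi$ is constant along $\xi$, the derivative of $P$ along $\xi$ equals $\varphi P$ for a rational function $\varphi$. As $P$ has no common factor, $\varphi$ is a polynomial. By homogeneity it is zero when $\xi=\partial/\partial z_i$, and constant when $\xi=(Xy,0)$.

Thus $P$ depends only on $y$. Let $\mathcal A\subset\mathbb N^{s+1}$ be the set of exponents occurring in its components. For each $X\in\mathfrak g$, the number $\sum_j\alpha_jX_{jj}$ is independent of $\alpha\in\mathcal A$.

Let $M_0$ be the real span of the differences of elements of $\mathcal A$. It is annihilated by $\mathfrak g$, so $\dim M_0\le s-b=r$. Let $(\gamma_i)$ be a basis of the lattice $M_0\cap\mathbb Z^{s+1}$. Dividing $P$ by one of its monomials shows that $\pi$ is a rational function $\psi$ of the $y^{\gamma_i}$. Since $\dim Y=r$, we get
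$$\dim M_0=r, \tag{3.1}$$
and $\psi$ is generically finite.

### Proof of (2)

Choose a smooth dense Zariski open set $Y_0\subset Y$ over which the graph of $\pi$ is flat, with reduced fibers having no component contained in $I$. For $w\in Y_0$ the fiber is $L_w$. It has pure dimension $q$ and constant degree, and $[L_w]$ depends continuously on $w$. By (F1), the $\mu_w$ form a continuous family of probability measures on $Y_0$, and $\pi_*\mu_w=\delta_w$.

A given proper subvariety of $\mathbb P^k$ contains no component of a general fiber of $\pi\circ f^n=\theta^n\circ\pi$. So for very general $w$, the following hold for all $n$:

- the set $\theta^{-n}(w)$ consists of $(\deg\theta)^n$ points of $Y_0$, where $\deg\theta$ is the topological degree;
- $f^{-n}(L_w)$ is the union of the $L_{w'}$ with $\theta^n(w')=w$;
- no component of $L_w$ lies in $\mathcal E$ or in the set of critical values of $f^n$.

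Fix such a $w$. Then
$$\nu_n:=d^{-kn}(f^n)^*\mu_w=d^{-rn}\sum_{\theta^n(w')=w}\mu_{w'}.$$
Indeed, where $f^n$ is a local biholomorphism this follows from $(f^n)^*T^q=d^{qn}T^q$, and neither side charges the critical set.

Comparing masses gives $\deg\theta=d^r$. By (F3), $\nu_n\to\mu$. Since $\pi$ is continuous $\mu$-almost everywhere,
$$d^{-rn}\sum_{\theta^n(w')=w}\delta_{w'}=\pi_*\nu_n\longrightarrow\pi_*\mu.$$
So $\mu_\theta$ exists and equals $\pi_*\mu$.

Let $\phi$ be a continuous function on $\mathbb P^k$. Put $\bar\phi(x)=\int\phi\,d\mu_{\pi(x)}$ if $x\notin I$ and $\pi(x)\in Y_0$, and $\bar\phi(x)=0$ otherwise. The formula for $\nu_n$ gives $\int\phi\,d\nu_n=\int\bar\phi\,d\nu_n$. The function $\bar\phi$ is bounded, and it is continuous on an open set of full $\mu$-measure. Passing to the limit gives $\int\phi\,d\mu=\int\bar\phi\,d\mu$, which is the required decomposition.

### Proof of (3)

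Let $h$ be the endomorphism of $\mathbb P^s$ induced by $H$, and write $p[y:z]=[y]$. By (1), $\pi=\pi'\circ p$ with $\pi'\circ h=\theta\circ\pi'$. We have $p_*\mu=\mu_h$: this is trivial if $a=0$, and follows from (2) otherwise. Hence $\pi'_*\mu_h=\mu_\theta$.

On a Zariski open subset of $\mathbb P^s$ there is an exact sequence
$$0\to(\mathfrak g/\mathbb C\,\mathrm{Id})\otimes\mathcal O\to\mathcal T_{\mathbb P^s}\to\pi'^*\mathcal T_Y\to0.$$
By (2.2), $Dh$ acts on the subbundle by the constant map $X\mapsto d\,\sigma X\sigma^{-1}$, which is $d$ times a map of finite order. It acts on the quotient by $D\theta$.

So in suitable rational frames $Dh$ is block triangular, with these two diagonal blocks. By (F4) for $h$, these matrices, the frames, and their inverses have log-integrable norms. By a standard consequence of Oseledets' theorem, the spectrum of such a triangular cocycle is the union, with multiplicities, of the spectra of its diagonal blocks. The exponents of $\mu_h$ are therefore those of $\mu_\theta$ together with $b$ copies of $\log d$.

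If $a=0$, then $f=h$ and $\Lambda_f-\Lambda_\theta=q\log d\ge\frac{q+1}2\log d$.

If $a\ge1$, we apply [DT, Theorems 1.4 and 1.6] to the linear projection $p$. They state that the exponents of $\mu_h$ occur, with multiplicities, among those of $\mu$, and that
$$\Lambda_f-\Lambda_h=\log d+\Lambda_0+\big\langle T^{a-1}\wedge(p^*T_h)^s\wedge[C],\,G_F-G_H\big\rangle\ \ge\ \tfrac{a+1}2\log d.$$
Here $\Lambda_0$ is the sum of the exponents of $f$ restricted to $\{y=0\}\simeq\mathbb P^{a-1}$, $C$ is the divisor of $\det D_zR$, and $G_F,G_H$ are the Green functions of $F,H$. Therefore
$$\Lambda_f-\Lambda_\theta=(b+1)\log d+\Lambda_0+\big\langle T^{a-1}\wedge(p^*T_h)^s\wedge[C],\,G_F-G_H\big\rangle, \tag{3.2}$$
and this is at least $(b+\frac{a+1}2)\log d\ge\frac{q+1}2\log d$. ∎

## 4. Proof of Theorem C

The polynomial maps $P\circ F$ and $\Theta\circ P$ define the same rational map. Their zero sets are the cones over $f^{-1}(I)$ and $I$, both of codimension at least $2$. So they agree up to a constant. After rescaling $\Theta$,
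$$P\circ F=\Theta\circ P,\qquad \deg\Theta=d,\qquad f^{-1}(I)=I.$$

Let $G_F=\lim d^{-n}\log\|F^n\|$, and define $G_\Theta$ in the same way on the punctured cone over $Y$. The convergence is uniform, and $G_\Theta-\log\|\cdot\|$ is a continuous function on $Y$. The currents $T$, $T_\theta$ and $S$ have potentials $G_F$, $G_\Theta$ and $\kappa^{-1}G_\Theta\circ P$.

As in the linear case of [DT], consider the relative Green function
$$u=G_F-\kappa^{-1}G_\Theta\circ P:\ \mathbb P^k\to(-\infty,+\infty].$$
It is continuous and satisfies
$$\{u=+\infty\}=I,\qquad u\circ f=d\cdot u,\qquad dd^cu=T-S\ \text{ on }\mathbb P^k\setminus I. \tag{4.1}$$

**Lemma.** *For $0\le j\le k$, the measure $T^{k-j}\wedge S^j$ has mass $e_j$. We have $1=e_0\ge e_1\ge\dots\ge e_k$, and $e_j>0$ for $j\le r$. If $e_j=1$, then $\operatorname{codim}I>j$.*

*Proof.* Resolve $\pi$ by a smooth projective modification of $\mathbb P^k$ that is an isomorphism outside $I$. Let $\eta$ and $\zeta$ be the pull-backs of the hyperplane classes of $\mathbb P^k$ and $\mathbb P^N$. By Bertini's theorem, $\deg_j\pi=\eta^{k-j}\zeta^j$.

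The pull-backs of $T$ and $T_\theta$ have continuous potentials and lie in the classes $\eta$ and $\zeta$. By (F1), their products do not charge the exceptional locus, and the statement on masses follows. The classes $\eta,\zeta$ are nef and $\kappa\eta-\zeta$ is effective, so $e_j\ge e_{j+1}$. Since $\pi$ is dominant, $e_j>0$ for $j\le r$.

Suppose that $\operatorname{codim}I\le j$. Intersect a general linear subspace $\mathbb P^j\subset\mathbb P^k$ with $j$ general members of the linear system defined by $P$. The intersection consists of $\deg_j\pi$ isolated points outside $I$, together with the nonempty set $I\cap\mathbb P^j$. By Bézout's inequality [Fu, §8.4], the degrees of its irreducible components add up to at most $\kappa^j$. So $\deg_j\pi<\kappa^j$. ∎

### Proof of (1)

By (F1), the measure $\nu=T^{k-j}\wedge S^j$ charges no proper algebraic set. We have $f^*T=dT$ and $f^*S=dS$. Hence $f^*\nu=d^k\nu$ away from $I$ and the critical set, and so everywhere. By (F3) and the Lemma, $\nu=e_j\mu$.

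### Proof of (2)

*Assume $T^{t+j}=T^t\wedge S^j$.* For $0\le i\le k-t-j$, wedge this identity on $\mathbb P^k\setminus I$ with $T^{k-t-j-i}\wedge S^i$. Comparing masses gives $e_i=e_{i+j}$. Since the sequence $(e_i)$ is nonincreasing, it is constant for $0\le i\le k-t$. So $e_{k-t}=1$, and the Lemma gives $\dim I<t$.

*Assume $\dim I<t$.* We argue as in [DT, Lemma 5.1]. A general linear subspace of codimension $t$ misses $I$. Averaging it over automorphisms close to the identity gives a smooth positive closed $(t,t)$-form $\omega$ of mass one, supported in $\{u\le c\}$ for some finite $c>0$. By (4.1), $(f^n)^*\omega$ is supported in $\{u\le cd^{-n}\}$. By (F2), $J_t\subset\{u\le0\}$. So $J_t\cap I=\varnothing$.

*Assume $J_t\cap I=\varnothing$.* Then $u$ is bounded on the compact invariant set $J_t$. Since $u\circ f^n=d^nu$, it vanishes there. On $\mathbb P^k\setminus I$ we obtain
$$T^t\wedge(T-S)=dd^c(uT^t)=0.$$
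Wedging with $T^i\wedge S^{j-1-i}$ and summing over $0\le i<j$ gives $T^{t+j}=T^t\wedge S^j$ outside $I$. Neither side charges $I$, so the identity holds on $\mathbb P^k$.

### Proof of (3)

The bound $\dim I\le k-2$ holds for every rational map. For the lower bound, note that $r+1$ general linear forms have no common zero on $Y$. So $I$ is defined by $r+1$ equations, and $\dim I\ge q-1$. By (2), hypothesis (H) is therefore equivalent to $\dim I=q-1$.

For $2\le c\le r+1$, consider the dominant map
$$\pi=[x_0^2:\dots:x_{c-1}^2:x_0x_c:\dots:x_0x_r]:\ \mathbb P^k\dashrightarrow\mathbb P^r.$$
It semi-conjugates the $d$-th power maps of $\mathbb P^k$ and $\mathbb P^r$. Its indeterminacy set $\{x_0=\dots=x_{c-1}=0\}$ has dimension $k-c$. This gives every value from $q-1$ to $k-2$.

### Proof of (4)

Suppose first that $P=Q(m_0,\dots,m_r)$, with nonconstant monomials in disjoint sets of variables and $Q$ weighted homogeneous. Every fiber of $(m_0,\dots,m_r):\mathbb C^{k+1}\to\mathbb C^{r+1}$ is nonempty of dimension $q$. Hence
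$$\dim I=q-1+\dim Q^{-1}(0).$$
So for such $P$, (H) holds if and only if $Q^{-1}(0)=\{0\}$.

It remains to show that $\dim I=q-1$ forces a factorization of this form. This step is akin to Wehlau's theorem on equidimensional torus representations [W]; we give a direct proof.

Use the coordinates of Theorem A and the set of exponents $\mathcal A$ from Section 3. Let $M$ be the real span of $\mathcal A$. All elements of $\mathcal A$ have the same positive degree, so $\dim M=r+1$ by (3.1). Put $K=M\cap\mathbb R_{\ge0}^{s+1}$, and let $\ell_0,\dots,\ell_s\in M^*$ be the restrictions of the coordinate functions.

The $\ell_i$ span $M^*$ and generate the dual cone $K^\vee$. This cone contains no line, because $K$ spans $M$. After renumbering, we may assume that $\ell_0,\dots,\ell_r$ form a basis of $M^*$ and generate extremal rays of $K^\vee$.

Since $\dim I<q$, the map $P$ does not vanish identically when $r$ of the variables are set to zero. Hence:

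$(*)$ *any $r$ of the forms $\ell_i$ have a common zero in $\mathcal A\subset K\setminus\{0\}$.*

Let $l>r$, and write $\ell_l=\sum_{i=0}^rc_i\ell_i$. There are three cases.

- At least two coefficients are positive, say $c_0$ and $c_1$. On $K$, the $r$ equations $\ell_l=\ell_2=\dots=\ell_r=0$ then force $\ell_0=\ell_1=0$. This contradicts $(*)$.
- Exactly one is positive, say $c_0$. Then $c_0\ell_0=\ell_l+\sum_{i\ge1}|c_i|\ell_i$, and extremality of $\ell_0$ gives $c_i=0$ for $i\ge1$.
- None is positive. Then $\ell_l\in K^\vee\cap(-K^\vee)=\{0\}$.

Thus each $\ell_l$ is a nonnegative multiple of one of $\ell_0,\dots,\ell_r$. The dual basis $v_0,\dots,v_r$ of $M$ therefore consists of nonnegative rational vectors with pairwise disjoint supports. Rescale them to be primitive integer vectors. Every element of $\mathcal A$ is then a combination of the $v_i$ with coefficients in $\mathbb N$. So $P=Q(m_0,\dots,m_r)$ with $m_i=y^{v_i}$, and $Q$ is weighted homogeneous because $P$ is homogeneous. ∎

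### An example where no change of base restores (H)

Let $g$ be any rational map of $\mathbb P^1$ of degree $d$, with lift $\tilde g$. On $\mathbb P^3=\mathbb P(\mathbb C^2\oplus\mathbb C^2)$ put
$$f[x:x']=[\tilde g(x):\tilde g(x')],\qquad \pi[x:x']=[x_0x_0':x_0x_1'+x_1x_0':x_1x_1'].$$
Then $\pi\circ f=\theta\circ\pi$, where $\theta$ is the endomorphism of $\mathbb P^2=\operatorname{Sym}^2\mathbb P^1$ induced by $g$.

Here $q=1$, and $I$ is the union of the lines $\{x=0\}$ and $\{x'=0\}$, so (H) fails. We have $\kappa=2$, and a general fiber is a pair of lines, so $e_2=\frac12$. Theorem C gives
$$T\wedge S^2=\tfrac12\,\mu,\qquad T\wedge S\ne T^2.$$

Suppose a rational map with the same tangent distribution as $\pi$ were holomorphic at a general point $[x:0]$. It is constant along the lines $t\mapsto[x:tx']$, so it would be independent of $x'$. This is impossible for a map of rank two. So (H) fails for every choice of base.
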